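\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\renewcommand{\O}{\mathcal O}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
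\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\bs}{\backslash}

\begin{document}
\title[Torsion homology and $K_2$ of number fields]{Torsion homology of lattices and $K_2$ of number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a symmetric space of noncompact type. We bound $\log|H_j(\Gamma,\Z)_\tors|$ linearly in the covolume for all irreducible lattices $\Gamma$ acting on $X$, with or without torsion, except for the nonarithmetic ones in dimensions $2$ and $3$, where no such bound exists. We also bound the tame kernel of a number field $F$ of given degree. Using the recently obtained zero-free half-plane for Dedekind zeta functions, we show that $\log|K_2(\O_F)|$ grows more slowly than any power of the discriminant.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a symmetric space of noncompact type and let $G$ be its isometry group. For a lattice $\Gamma\subset G$ we write $H_j(\Gamma)$ for the group homology with integral coefficients. The rank of $H_j(\Gamma)$ is at most a constant times $\vol(\Gamma\bs X)$. This is due to Gromov \cite{BallGS} when $\Gamma$ is torsion-free and to Samet \cite{Samet} in general.

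For torsion-free $\Gamma$ the same bound is known for $\log|H_j(\Gamma)_\tors|$. It was proved by Gelander \cite{Gel04} for nonuniform arithmetic lattices, by Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR} for all arithmetic lattices, and by Bader, Gelander and Sauer \cite{BGS} in rank one and dimension at least $4$. Less is known when $\Gamma$ has torsion. Emery \cite[Theorem 1.1]{Emery} treated nonuniform arithmetic lattices, assuming that all irreducible lattices in the ambient group have trivial rational homology in degrees $1,\dots,j$. Senska \cite{Senska} gave bounds for hyperbolic orbifolds with constants that depend on the orders of the finite subgroups. Kapon and Slutsky \cite{KS} bounded the Betti numbers of negatively curved orbifolds over any field. Our first theorem needs none of these restrictions.

\begin{theorem}\label{thm:torsion}
For every $j\ge1$ there is a constant $C=C(X,j)$ such that
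\[
\log|H_j(\Gamma)_\tors|\le C\vol(\Gamma\bs X)
\]
for every irreducible arithmetic lattice $\Gamma\subset G$. If $\dim X\ge4$, this holds for every irreducible lattice $\Gamma\subset G$.
\end{theorem}

The two exceptions are necessary. The $(m,m,m)$ triangle groups in dimension $2$, and the Dehn fillings of the figure-eight knot complement in dimension $3$, have bounded covolume and unbounded torsion in $H_1$. The linear rate cannot be lowered in general (Remark \ref{rmk:sharp}), although sublinear bounds hold in some higher rank situations \cite{ABFG,Slutsky}.

Emery's motivation was the finite group $K_2(\O_F)$, where $F$ is a number field of degree $d$ and discriminant $D_F$. For totally imaginary $F$ he showed that the part of $K_2(\O_F)$ prime to $6w_F$, with $w_F$ the number of roots of unity in $F$, has logarithmic order
\[
O_d\bigl(|D_F|^2(\log|D_F|)^{d-1}\bigr)
\]
\cite[Theorem 1.3]{Emery}. The bounds available for all $K$-groups \cite{Soule03,BEH,dlT} involve higher powers of $|D_F|$. We prove the following, for every signature and with no prime inverted.

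\begin{theorem}\label{thm:K2}
Let $F$ be a number field of degree $d\ge2$.
\begin{enumerate}
\item For every $\varepsilon>0$ we have $\log|K_2(\O_F)|\le C(d,\varepsilon)|D_F|^{1+\varepsilon}$.
\item If $\zeta_F(s)$ has no zero with $\operatorname{Re}s>31/32$, then
\[
\log|K_2(\O_F)|\le\exp\Bigl(C(d)\sqrt{\log|D_F|\,\log\log|D_F|}\Bigr).
\]
\end{enumerate}
\end{theorem}

Cureton and Thorner \cite{CT}, extending \cite{OAI}, have shown that $\zeta_F(s)\ne0$ for $\operatorname{Re}s>31/32$ for every number field $F$; see also Liu \cite{Liu}. With their theorem, (2) holds for all $F$, and in particular
\[
\log|K_2(\O_F)|\le C(d,\varepsilon)|D_F|^{\varepsilon}\qquad\text{for every }\varepsilon>0 .
\]
As these are recent preprints, we have left the hypothesis in the statement. Nothing else in this article depends on them.

Theorem \ref{thm:K2} is not deduced from Theorem \ref{thm:torsion}, since a bound by the covolume always costs a power of $|D_F|$. We show instead that a character of $K_2(\O_F)$ is determined by its approximate values on a short list of symbols. The prime-by-prime use of Steinberg relations goes back to Bass and Tate \cite{BT}, and was made explicit in \cite{Gro,BG}. The use of smooth ideals and random choices is borrowed from subexponential class group algorithms \cite{HM}.

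Soul\'e has conjectured a bound $\log|K_m(\O_F)_\tors|\le C(m,d)\log|D_F|$ \cite[\S5]{Soule03}. For $m=2$ and $F$ totally real this follows, at least away from $2$, from the Birch--Tate formula. For fields with a complex place, Theorem \ref{thm:K2} falls short of the conjecture.

\section{Bounds for torsion homology. The arithmetic case}\label{sec:arith}

In this section and the next, implied constants depend only on $X$ and $j$. Put $d_\gamma(x)=d(x,\gamma x)$ and
\[
\nu(x)=\#\{\gamma\in\Gamma: d_\gamma(x)\le1\}.
\]
Covering a ball of radius $R$ by balls of radius $1/2$ gives
\begin{equation}\label{eq:packing}
\#\{\gamma: d(x,\gamma y)\le R\}\ll_R\nu(y),\qquad \nu(x)\ll_R\nu(y)\ \text{ if }d(x,y)\le R.
\end{equation}
In particular the image of $B(x,\rho/2)$ in $\Gamma\bs X$ has volume $\gg_\rho1/\nu(x)$. So if points $x_i$ have $\rho$-separated images in $\Gamma\bs X$, and $B$ is the union of the images of the balls $B(x_i,\rho/2)$, then
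\begin{equation}\label{eq:sum}
\sum_i\nu(x_i)^b\ll_{\rho,b}\int_B\nu^{b+1}\qquad(b\ge0).
\end{equation}

\begin{lemma}[Gabber, cf.\ \cite{Soule99}]\label{lem:Gabber}
The torsion subgroup of the cokernel of an integral matrix with $b$ rows has order at most the product of the Euclidean norms of the nonzero rows. It also has order at most $\alpha^b$, if $\alpha\ge1$ bounds the norms of the columns.
\end{lemma}

Indeed this order divides any nonzero minor of maximal size, and Hadamard's inequality applies. The next lemma replaces the nerve theorem. It does not ask for contractible intersections.

\begin{lemma}\label{lem:nerve}
Let $W$ be a $\Gamma$-space that receives an equivariant map from a contractible $\Gamma$-space. Let $(U_v)_{v\in V}$ be an open cover of $W$ indexed by a free $\Gamma$-set, with $\gamma U_v=U_{\gamma v}$. Let $C_q$ be the free abelian group on the tuples $(v_0,\dots,v_q)$ with $\bigcap U_{v_i}\neq\emptyset$, with the usual boundary. Then a free $\Z\Gamma$-resolution $F_*$ of $\Z$ has an equivariant chain map to $C_*$ that preserves augmentations. In particular $H_j(\Gamma)$ is a direct summand of $H_j(C_*\otimes_\Gamma\Z)$.
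\end{lemma}

\begin{proof}
Write $S_*$ for singular chains. The total complex of the double complex $\bigoplus S_q(U_{v_0}\cap\dots\cap U_{v_p})$ maps to $S_*(W)$ by a quasi-isomorphism, and to $C_*$ by augmentation. The hypothesis gives a chain map $F_*\to S_*(W)$. As $F_*$ is free, this map lifts up to homotopy to the total complex. Finally $C_*$ is free, so it maps to $F_*$, and the composite $F_*\to F_*$ is homotopic to the identity.
\end{proof}

Call $\gamma\in\Gamma$ \emph{cuspidal} if it is parabolic when $X$ has rank one, or unipotent and nontrivial when $X$ has higher rank. Fix $\epsilon>0$ such that $2\epsilon$ is below the Margulis constant of $X$, and put
\[
Y=\{x\in X: d_\gamma(x)\ge\epsilon\text{ for all cuspidal }\gamma\}.
\]
The following argument is in the manner of \cite{BallGS,Gel11}.

\begin{lemma}\label{lem:retract}
The quotient $\Gamma\bs Y$ is compact, and there is an equivariant map $X\to Y$.
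\end{lemma}

\begin{proof}
Along a sequence that leaves every compact subset of $\Gamma\bs X$, the least displacement of a cuspidal element tends to $0$ \cite[Ch.~XI]{Rag}. This gives the compactness.

Choose a smooth $\phi:(0,\infty)\to[0,\infty)$ with $\phi'<0$ on $(0,2\epsilon)$, $\phi=0$ on $[2\epsilon,\infty)$, $\phi(\epsilon)=1$ and $\phi(0^+)=\infty$. The function $\Psi=\sum_{\gamma\text{ cuspidal}}\phi\circ d_\gamma$ is smooth, invariant, and proper on $\Gamma\bs X$. The elements that contribute at a point $x$ generate a virtually nilpotent group. In rank one they have a common fixed point at infinity. In higher rank their Zariski closure is connected and nilpotent, hence unipotent, so they lie in the unipotent radical of a minimal parabolic subgroup. In both cases there is a geodesic ray from $x$ along which all these convex functions $d_\gamma$ have negative derivative. Hence $\nabla\Psi\ne0$ wherever $\Psi>0$, and the gradient flow retracts $X$ equivariantly onto $\{\Psi\le1/2\}\subset Y$.
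\end{proof}

Suppose now that $\Gamma$ is irreducible and arithmetic. Let $\Gamma^\circ=\Gamma\cap G^\circ$, and let $m$ be the degree of its trace field. We use the following result, which allows torsion.

\begin{theorem}[{\cite[Theorem D]{FHR}, restated in \cite{FHR2}}]\label{thm:FHR}
There are $c_1,c_2>0$, depending only on $X$, such that the set of points of $\Gamma^\circ\bs X$ with injectivity radius at most $c_1m$ has volume at most $e^{-c_2m}\vol(\Gamma^\circ\bs X)$.
\end{theorem}

\begin{lemma}\label{lem:nu}
On $Y$ we have $\nu\ll m^{2\dim G}$.
\end{lemma}

\begin{proof}
By \eqref{eq:packing} it suffices to count elements of $\Gamma^\circ$. Let $x=gK\in Y$, where $X=G/K$, and let $\gamma\in\Gamma^\circ$, $\gamma\neq1$. We claim that $\|\Ad(g^{-1}\gamma g)-1\|\gg m^{-2}$. If $\gamma$ is unipotent, this follows from $d_\gamma(x)\ge\epsilon$.

Otherwise $\Ad\gamma$ has an eigenvalue $\lambda\ne1$. It is an algebraic integer of degree $\ll m$. Its conjugates off the unit circle are again eigenvalues of $\Ad\gamma$, because the other archimedean places give compact groups. If $\lambda$ is a root of unity, its order is $\ll m^2$, so $|\lambda-1|\gg m^{-2}$. If not, its logarithmic Mahler measure is $\gg(\log3m)^{-3}$ by Dobrowolski's theorem \cite{Dob}, so some eigenvalue $\lambda'$ has $|\lambda'|-1\gg(\log 3m)^{-3}$. This proves the claim.

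The elements $g^{-1}\gamma g$ with $d_\gamma(x)\le1$ therefore form a $\gg m^{-2}$-separated subset of a fixed compact subset of $G$.
\end{proof}

We can now prove Theorem \ref{thm:torsion} for arithmetic $\Gamma$. Choose points $x_i\in Y$, $i\in I$, whose images form a maximal $1$-separated subset of $\Gamma\bs Y$. Apply Lemma \ref{lem:nerve} to the cover of $Y$ by the balls $B(\gamma x_i,1)$, indexed by $\Gamma\times I$. For given $i$, only boundedly many orbits $\Gamma x_{i'}$ meet $B(x_i,2)$. So by \eqref{eq:packing} the rank of $C_j\otimes_\Gamma\Z$ is $\ll\sum_i\nu(x_i)^j$. The boundary of a basis element of degree $j+1$ has norm at most $j+2$. Lemma \ref{lem:Gabber} and \eqref{eq:sum} give
\[
\log|H_j(\Gamma)_\tors|\ll\int_B\nu^{j+1}.
\]
On $B$ we have $\nu\ll m^{2\dim G}$. If $c_1m\ge1$, Theorem \ref{thm:FHR} shows that $\nu\ll1$ outside a set of volume $\ll e^{-c_2m}\vol(\Gamma\bs X)$. In all cases the integral is $\ll\vol(\Gamma\bs X)$. \qed

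\section{Bounds for torsion homology. The nonarithmetic case}\label{sec:rank1}

By the arithmeticity theorems of Margulis, Corlette and Gromov--Schoen, it remains to treat real and complex hyperbolic spaces of real dimension $n\ge4$. We normalize the curvature to be $-1$, respectively to lie in $[-4,-1]$. The volume entropy $h$ is then $n-1$, respectively $n$. Let $Y^+$ be the set where all parabolic elements of $\Gamma$ have displacement at least $\epsilon/2$.

The hypothesis $n\geq 4$ is used only in the next proposition. Its proof is a contraction inequality in the spirit of Eskin and Margulis \cite{EM}.

\begin{prop}\label{prop:moment}
There is $c=c(X)>0$ such that $\int_{\Gamma\bs Y^+}\nu^{1+c}\ll\vol(\Gamma\bs X)$.
\end{prop}

\begin{proof}
Let $\|\cdot\|_x$ be the norm on the Lie algebra $\fg$ given by the Cartan involution at $x$. Let $\Lambda$ be the set of semisimple $\xi\in\fg$ with $\exp\xi\in\Gamma$. By the Zassenhaus lemma \cite[Theorem 8.16]{Rag} there is $r_0=r_0(X)>0$ such that the $\exp\xi$ with $\xi\in\Lambda$ and $\|\xi\|_x\le r_0$ lie in a connected nilpotent group. Being semisimple, they commute. So these $\xi$ span an abelian subalgebra $\ft_x$ of semisimple elements. Its dimension is at most the rank of $\fg\otimes\C$. This rank is $\lfloor(n+1)/2\rfloor\le h-1$ in the real case and $h/2$ in the complex case.

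Let $s$ be large, let $\delta\le r_0e^{-2s}$, and put
\begin{align*}
\mu(x)&=\#\{\xi\in\Lambda:\|\xi\|_x\le\delta\},\\
\mu^*(x)&=\#\{\xi\in\Lambda:\|\xi\|_y\le\delta\text{ for some $y$ with }d(x,y)=s\}.
\end{align*}
Taking differences, we see that a subset of $\Lambda\cap\ft_x$ of diameter at most $\delta$ has at most $\mu(x)$ elements. We claim that
\begin{equation}\label{eq:mustar}
\mu^*(x)\le o(e^{hs})\,\mu(x)\qquad(s\to\infty),
\end{equation}
uniformly in $\Gamma$, $x$ and $\delta$.

In the real case the elements counted by $\mu^*(x)$ lie in the ball of radius $\delta e^s$ in $\ft_x$. This ball is covered by $O(e^{(h-1)s})$ sets of diameter $\delta$. In the complex case they lie in the ball of radius $\delta e^{2s}$, and the same argument works unless $\dim\ft_x=h/2\ge2$. In that case, note that a transvection of length $s$ expands the highest root space by $e^{2s}$ and the other root spaces by at most $e^s$. So the elements lie within $\delta e^s$ of the cone $\mathcal R$ of matrices of rank at most one in $\fg=\mathfrak{su}(n/2,1)$. A real plane of Hermitian matrices always contains a matrix of rank at least $2$. Hence $\mathcal R$ meets any subspace $\ft$ of dimension $h/2$ in a proper algebraic subset. By compactness of the Grassmannian, the part of the unit ball of $\ft$ within $2e^{-s}$ of $\mathcal R$ has volume $o(1)$, uniformly in $\ft$. Thus $o(e^{hs})$ sets of diameter $\delta$ suffice, and \eqref{eq:mustar} follows. We also obtain $\mu(y)\le C_s\mu(x)$ when $d(x,y)=s$, with $C_s$ depending only on $X$ and $s$.

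For $0\neq\xi\in\Lambda$ with $\exp\xi\ne1$, let $M_\xi$ be the fixed set or the axis of $\exp\xi$, and let $\Gamma_\xi$ be the stabilizer of $\xi$ in $\Gamma$. Flowing for time $s$ along the geodesics normal to $M_\xi$ is an injective $\Gamma_\xi$-equivariant map of $X\smallsetminus M_\xi$ into itself. The hypersurfaces equidistant from $M_\xi$ are convex, so by Riccati comparison the Jacobian is $\gg e^{hs}$. We unfold the integral below as a sum of integrals over the spaces $\Gamma_\xi\bs X$, apply the flow in each of them, and fold again:
\[
\int_{\Gamma\bs X}(\mu-1)\mu^c\ll e^{-hs}C_s^c\int_{\Gamma\bs X}\mu^*\mu^c\le o(1)\,C_s^c\int_{\Gamma\bs X}\mu^{1+c}.
\]
Fix $s$ large, and then $c$ with $C_s^c\le2$, so that the left side is at most $\frac12\int\mu^{1+c}$.

The integrals are finite. Indeed, far out in a cusp the elements counted by $\mu$ are commuting elliptic elements, and the finite subgroups of the given $\Gamma$ have bounded order by Selberg's lemma. So $\int\mu^{1+c}\le2\int\mu^c$, and H\"older's inequality gives $\int\mu^{1+c}\ll\vol(\Gamma\bs X)$.

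Finally fix $\delta$ small in terms of $X$. By the pigeonhole principle there are $\gg\nu(x)$ elements of $\Gamma$ of the form $\exp\xi$ with $\|\xi\|_x\le\delta$. If $x\in Y^+$ none of them is parabolic, so $\nu\ll\mu$ on $Y^+$.
\end{proof}

We next map $X$ to a complex with few cells and finite stabilizers. Fix $\rho>0$ small in terms of $X$. Let $\Gamma_r(x)$ be the group generated by the $\gamma$ with $d_\gamma(x)<r$. The function $r(x)=\inf\{r:\Gamma_r(x)\text{ is infinite}\}$ is invariant and $2$-Lipschitz.

Suppose that $x\in Y$ and $r(x)<100\rho$. By the Margulis lemma $\Gamma_{100\rho}(x)$ has a nilpotent subgroup of bounded index, which is generated by elements of displacement $O(\rho)$ at $x$. One of these has infinite order. It is not parabolic, so it has an axis $a(x)$, and $\Gamma_{100\rho}(x)$ preserves $a(x)$. If $r(x)<60\rho$, then $a(y)=a(x)$ for all $y\in Y$ within $10\rho$ of $x$. We call these axes \emph{short}. By the Margulis lemma again, distinct short axes are at distance at least $\rho$, and their $\rho$-neighbourhoods lie in $Y^+$.

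For a short axis $a$, let $\ell_a$ be the least translation length along $a$, let $\Phi_a$ be the finite group fixing $a$ pointwise, and choose $p_a\in a$. Then $|\Phi_a|/\ell_a\ll\nu(p_a)$. Let $Y'=\{x\in Y:r(x)\ge10\rho\}$, and choose points $x_i\in Y'$ whose images form a maximal $\rho$-separated subset of $\Gamma\bs Y'$. By \eqref{eq:sum} and Proposition \ref{prop:moment},
\begin{equation}\label{eq:logsum}
\sum_i\log(2\nu(x_i))+\sum_{a\bmod\Gamma}\log(2|\Phi_a|/\ell_a)\ll\vol(\Gamma\bs X).
\end{equation}

Cover $Y'$ by the connected components $U$ of the sets $\Gamma\cdot B(x_i,\rho)$. We call $i$ the \emph{type} of $U$, and the points $\gamma x_i\in U$ its \emph{centres}. If $x$ is a centre of $U$, the stabilizer $\Gamma_U$ is the finite group $\Gamma_{2\rho}(x)$. Let $Z_0$ be the nerve of this cover. The vertices of a simplex have distinct types, so its stabilizer fixes it pointwise. Centres of different sets $U$ are $\rho$-separated. Any simplex with a vertex of type $i$ has a translate whose sets all meet $B(x_i,\rho)$. Hence each type occurs in a bounded number of orbits of simplices. A partition of unity gives an equivariant map $f_0:Y'\to Z_0$.

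Let $Z_a\subset Z_0$ be the full subcomplex on the $U$ whose centres $x$ satisfy $r(x)<40\rho$ and $a(x)=a$. Subdivide $a$ invariantly into edges of length $\ell_a$, or at the centres of reflection if its stabilizer contains a reflection of $a$. For each vertex $U$ of $Z_a$ there is a vertex of $a$ that is fixed by $\Gamma_U$ and lies at bounded distance from the projections of the centres of $U$. Choose these equivariantly and extend affinely. This gives cellular maps $g_a:Z_a\to a$ that send each edge to a path of $O(1/\ell_a)$ edges. Let $Z$ be obtained by attaching the mapping cylinders of all the $g_a$ to $Z_0$.

Define $f:Y\to Z$ as follows. Where $r(x)\ge30\rho$, put $f=f_0$. As $r(x)$ decreases from $30\rho$ to $20\rho$, move along the cylinder from $f_0(x)$ to $g_af_0(x)$, where $a=a(x)$. As $r(x)$ decreases to $10\rho$, move along $a$ to the orthogonal projection of $x$. Use this projection where $r(x)\le10\rho$. Composing with Lemma \ref{lem:retract}, we get an equivariant map $f:X\to Z$.

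\begin{lemma}\label{lem:lcm}
For $U$ of type $i$, the least common multiple $e_U$ of the orders $|\Gamma_y|$, $y\in U$, of the point stabilizers satisfies $e_U\ll\nu(x_i)$.
\end{lemma}

\begin{proof}
We may assume $x_i\in U$ and consider only $y\in B(x_i,\rho)$. By Jordan's theorem $\Gamma_U$ has a normal abelian subgroup $A$ of bounded index. For each prime $p$, let $A_p$ be a $p$-subgroup of $A$ of largest order among those that fix a point of $B(x_i,\rho)$. Then $e_U\ll\prod_p|A_p|$.

The projection onto the fixed set of one $A_p$ is $1$-Lipschitz and preserves the fixed sets of the others. Start at $x_i$ and project repeatedly onto a fixed set that does not contain the current point. Each step has length at most $\rho$ and lowers the dimension of the intersection of the fixed sets used so far. Hence $\prod_pA_p$ fixes a point within $n\rho$ of $x_i$, and its order is at most $\nu(x_i)$.
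\end{proof}

We can now finish the proof of Theorem \ref{thm:torsion}. Triangulate $X$ equivariantly. For $W=X$ or $Z$, consider the equivariant homology spectral sequence \cite[\S VII.7]{Brown}, with
\[
E^1_{pq}(W)=\bigoplus_{\sigma\bmod\Gamma}H_q(\Gamma_\sigma),
\]
where $\sigma$ runs over the $p$-cells. For $W=X$ it converges to $H_{p+q}(\Gamma)$. Since $X$ is the classifying space for proper actions, $f$ has an equivariant left homotopy inverse. So $E^2_{pq}(X)\to E^2_{pq}(Z)$ is injective. The groups $E^2_{pq}(Z)$ are finite for $q>0$, and $E^2_{j0}(Z)=H_j(\Gamma\bs Z)$. Therefore
\begin{equation}\label{eq:ss}
|H_j(\Gamma)_\tors|\le|H_j(\Gamma\bs Z)_\tors|\prod_{q=1}^j|E^2_{j-q,q}(X)|.
\end{equation}

The rows of the boundary matrices of $\Gamma\bs Z$ have bounded norm, except for those indexed by the cells of an axis $a$. There are at most three such cells for each orbit of axes. Their rows have norm $\ll(1+n_a)/\ell_a$, where $n_a$ is the number of orbits of simplices in $Z_a$. By Lemma \ref{lem:Gabber} and \eqref{eq:logsum}, the logarithm of the first factor in \eqref{eq:ss} is $\ll\vol(\Gamma\bs X)$.

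Now let $q>0$. Replace $f$ by an equivariant cellular approximation that maps each closed cell $\tau$ into the smallest subcomplex containing $f(\tau)$. Suppose that this subcomplex contains a cell $\sigma$ or $\sigma\times(0,1)$, where $\sigma$ is a simplex of $Z_0$ with a vertex $U$. By the construction of $f$, the group $\Gamma_\tau$ then fixes a point of $U$, so $e_U$ annihilates $H_q(\Gamma_\tau)$. Hence the component of the image of $E^1_{pq}(X)$ in $H_q(\Gamma_\sigma)$ is annihilated by $e_U$. The components on the cells of an axis $a$ are annihilated by $2|\Phi_a|$.

By Jordan's theorem, $H_q$ of a finite subgroup of $\mathrm O(n)$ has a bounded number of generators. Lemma \ref{lem:lcm} and \eqref{eq:logsum} now show that the image of $E^1_{pq}(X)$ in $E^1_{pq}(Z)$ has logarithmic order $\ll\vol(\Gamma\bs X)$. By injectivity the same is true of $E^2_{pq}(X)$. This bounds the remaining factors of \eqref{eq:ss}. \qed

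\begin{rmk}\label{rmk:sharp}
The reflection group of the right-angled $120$-cell in hyperbolic $4$-space retracts onto $\Z/2*\Z/2*\Z/2$. For every $k$, the latter group has a subgroup of index $k$ with at least $k$ free factors $\Z/2$. Its preimage is a lattice of covolume proportional to $k$, and $H_j$ of this lattice contains $(\Z/2)^k$ for all odd $j$.
\end{rmk}

\section{Three lemmas about number fields}

From now on $F$ has degree $d\ge2$, $\O=\O_F$ and $D=|D_F|$. Implied constants depend only on $d$. By Hermite's theorem we may assume that $D$ is large. We write $A\lesssim B$ for $A\le(\log D)^{O(1)}B$, and call a quantity \emph{polynomial} if it is at most $D^{O(1)}$.

The height of $x\in F$ with denominator ideal $\fd$ is
\[
\hgt(x)=N\fd\prod_\sigma\max(1,|\sigma x|),
\]
where $\sigma$ runs over the $d$ complex embeddings. Recall that $\hgt(1/x)=\hgt(x)$, that $\hgt(xy)\le\hgt(x)\hgt(y)$, and that $\hgt(x+y)\le2^d\hgt(x)\hgt(y)$. There are polynomially many nonzero elements of polynomial height, and on them the \emph{dyadic type} $(\lfloor\log_2|\sigma x|\rfloor)_\sigma$ takes $\lesssim1$ values. For polynomial $T$ there are $\lesssim T$ integral ideals of norm at most $T$.

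Let $\T=\R/\Z$, and let $\|\cdot\|$ be the distance to $0$ in $\T$. For a homomorphism $\omega:K_2(F)\to\T$ we write $\omega(x,y)$ for its value on the symbol $\{x,y\}$. This function is bimultiplicative and skew-symmetric, with $\omega(x,1-x)=0$ and $\omega(x,x)=\omega(x,-1)$. The group $K_2(\O)$ is the common kernel of the tame symbols $\partial_\p:K_2(F)\to(\O/\p)^\times$. We normalize these by $\partial_\p\{\pi,u\}=u\bmod\p$ for a uniformizer $\pi$ and a unit $u$ at $\p$.

\begin{lemma}\label{lem:vanish}
There is $A=A(d)$ with the following property. If $\|\omega(x,y)\|\le1/A$ for all $x,y\in F^\times$ of height at most $D^A$, then $\omega$ vanishes on $K_2(\O)$.
\end{lemma}

\begin{proof}
Let $\Gamma=\SL_5(\O)$. By \cite{BMS}, \cite[\S5]{Milnor} and \cite{vdK}, the Steinberg extension identifies $H_2(\Gamma)$ with $K_2(\O)$. This group is finite \cite{Garland}.

Gaussian elimination lifts each $g\in\SL_6(F)$ to a word $s(g)$ of bounded length in the generators $x_{ij}(r)$ of $\St_6(F)$. If the entries of $g$ have polynomial height, so do the parameters $r$. Let $c(g,g')\in K_2(F)$ be the cocycle $s(g)s(g')s(gg')^{-1}$.

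If $g$ and $g'$ have polynomial height, then $c(g,g')$ is a product of a bounded number of symbols with entries of polynomial height. To see this, fix the shape of a word, and consider the $\Q$-variety of parameters for which it maps to $1\in\SL_6$. At the generic point of an irreducible closed subvariety, the word is a product of symbols \cite[\S9]{Milnor}. This identity uses finitely many Steinberg relations, so it holds on a dense open subset. By Noetherian induction, finitely many identities suffice. They do not depend on $F$, and their entries are rational functions of the parameters.

Consider the positive definite Hermitian forms $q=\sum_\sigma q_\sigma$ on $F^5\otimes\R$. Let $W$ be the set of those that have minimum $1$ on $\O^5\smallsetminus\{0\}$ and whose minimal vectors span $F^5$ over $F$. It is $\Gamma$-invariant, and it is contractible by a theorem of Ash \cite{Ash}, already used for $K$-groups in \cite{Soule03}. Let $V\subset\GL_5(F)$ be the free $\Gamma$-set of matrices with entries in $\O$. The open sets
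\[
U_b=\{q\in W: q(v)<2\text{ for every column $v$ of }b\}\qquad(b\in V)
\]
cover $W$.

Let $q\in U_b\cap U_{b'}$. Minkowski's theorem gives $\prod_\sigma(\det q_\sigma)^{-1/2}\ll D^{5/2}$. By Hadamard's inequality, a determinant $\Delta$ formed from columns of $b$ and $b'$ satisfies $|\sigma\Delta|\ll(\det q_\sigma)^{-1/2}$. By Cramer's rule the entries of $b^{-1}b'$ have height $\ll D^{5/2}$.

Let $C_*$ be the complex of Lemma \ref{lem:nerve} for this cover, and let $\iota(g)=\operatorname{diag}(g,\det g^{-1})\in\SL_6(F)$. Consider the invariant $\T$-valued cocycle
\[
(b_0,b_1,b_2)\mapsto\omega\bigl(c(\iota(b_0^{-1}b_1),\iota(b_1^{-1}b_2))\bigr)
\]
on $C_*$. If $A$ is large, its values are within $1/10$ of $0$. Their lifts to $[-\frac1{10},\frac1{10}]$ therefore form a real cocycle. The composite of $F_*\to C_*$ with the map to the bar resolution of $\SL_6(F)$ given by $\iota$ induces the natural map on homology. So the restriction of $\omega$ to $H_2(\Gamma)=K_2(\O)$ lifts to a homomorphism into $\R$. This homomorphism is zero because the group is finite.
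\end{proof}

\begin{lemma}\label{lem:box}
Let $\fb$ be a fractional ideal, and let $\rho_\sigma=\rho_{\bar\sigma}>0$ be such that $Q=\prod_\sigma\rho_\sigma/N\fb\ge D^d$. Then every coset of $\fb$ has $\asymp QD^{-1/2}$ points in the box $|\sigma x|\le\rho_\sigma$.
\end{lemma}

\begin{proof}
Rescale so that the box is the unit ball of the sup norm. The lattice $\fb$ then has covolume $\asymp D^{1/2}/Q$. Its first minimum is at least $Q^{-1/d}$, since nonzero elements have norm at least $N\fb$. By Minkowski's second theorem its last minimum is $\ll D^{1/2}Q^{-1/d}\le D^{-1/2}$. The number of points is therefore comparable to the volume divided by the covolume.
\end{proof}

For a set $S$ of prime ideals, an \emph{$S$-ideal} is a product of integer powers of primes in $S$. An \emph{$S$-unit} is an element that generates an $S$-ideal.

\begin{lemma}\label{lem:gen}
Let $|S|\ge1$ and $H\geq 2$ be polynomial. There is a set $\Sigma$ of $S$-units, with $|\Sigma|\lesssim|S|$, such that every $S$-unit of height at most $H$ is a product of distinct elements of $\Sigma$ with exponents $\pm1$.
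\end{lemma}

\begin{proof}
Take $\Sigma$ maximal among the sets of $S$-units of height at most $H$ whose subsets have distinct products. Maximality gives the generation property. Let $m=|\Sigma|$. The $2^m$ products have height at most $H^m$. An $S$-unit is determined up to $O(1)$ possibilities by its valuations and its dyadic type. Hence $2^m\le O(m\log H)^{|S|+d}$, and $m\lesssim|S|$.
\end{proof}

\section{Steinberg relations between $S$-units}\label{sec:rel}

Let $P$ be a nonempty set of primes of norm at most $D$, and let $D^{-1}\le\delta\le1$. We assume the following, for a constant $C_0=C_0(d)$ large enough to cover the three values of $T$ used in the sequel.
\begin{itemize}
\item[($*$)] For $1\le m\le C_0$, the interval $[D^m,D^{m+1}]$ contains a number $T$ such that there are at least $\delta T$ integral $P$-ideals of norm at most $T$.
\end{itemize}
We use the following remark twice. If $M$ subsets of a finite set each have density at least $\kappa$, then some set of $\lceil\kappa^{-1}\log 2M\rceil$ elements meets all of them, as a random choice shows.

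\begin{lemma}\label{lem:cover}
Let $H$ be polynomial. There is a set $S\supset P$ of primes of polynomial norm, with $|S|\lesssim|P|\delta^{-1}$, such that:
\begin{enumerate}
\item for each integral ideal $\fa$ of norm at most $H$, there is $x_\fa\in F^\times$ of polynomial height such that $x_\fa\fa^{-1}$ is an $S$-ideal;
\item for each $\p\notin S$ of norm at most $H$, every class in $(\O/\p)^\times$ contains an $S$-unit of polynomial height.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $T\ge HD^d$ as in ($*$). To treat both statements at once, let $(\fa,\fm)$ be $(\fa,\O)$ or $(\O,\p)$ with $\p\notin P$, and let $r$ be a unit class modulo $\fm$.

Consider the pairs $(\fs,z)$, where $\fs$ is an integral $P$-ideal of norm at most $T$, and $z\in\fa\fs^{-1}$ is nonzero with
\[
z\equiv r\bmod\fm,\qquad|\sigma z|\le(TN\fa/N\fs)^{1/d}\quad\text{for all }\sigma.
\]
By Lemma \ref{lem:box} there are $\gg\delta T^2/(D^{1/2}N\fm)$ such pairs. In each of them $z$ has polynomial height, and $\fc=z\fs\fa^{-1}$ is an integral ideal of norm at most $T$, prime to $\fm$.

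Given $\fc$, the pair is determined by $t=1/z$. This element lies in a fixed coset of $\fm(\fa\fc)^{-1}$ and has $\prod|\sigma t|\le T/N(\fa\fc)$. Applying Lemma \ref{lem:box} to each dyadic type of $t$, we find $\lesssim T/(D^{1/2}N\fm)$ pairs for each $\fc$. So the ideals $\fc$ that occur have density $\gtrsim\delta$ among the integral ideals of norm at most $T$.

There are polynomially many triples $(\fa,\fm,r)$. Hence some set of $\lesssim\delta^{-1}$ ideals contains a suitable $\fc$ for each triple. Let $S$ consist of $P$ and the prime factors of these ideals.
\end{proof}

Put $\eta=(\log D)^{-3}$. The next lemma supplies the relations.

\begin{lemma}\label{lem:rel}
Let $H$ be polynomial. There is a set $S\supset P$ of primes of polynomial norm, with $|S|\lesssim|P|\delta^{-2}$, with the following property. Let $\p\notin P$ have norm at most $H$. Let $y\equiv1\bmod\p$ have height at most $H$ and denominator $\fd$. Let $\psi:F^\times\to\T$ be a homomorphism. Then there is a $P$-unit $z$ of polynomial height such that $\|\psi(z)\|\le\eta$, $zy\ne1$, and $(1-zy)\fd\p^{-1}$ is an $S$-ideal.
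\end{lemma}

\begin{proof}
Take $T\ge HD^{d+1}$ as in ($*$), and let $M\ge\delta T$ be the number of integral $P$-ideals of norm at most $T$. For each such ideal $\fa$, Minkowski's theorem gives a nonzero $\alpha_\fa\in\fa^{-1}$ with $|\sigma\alpha_\fa|\le(D^{1/2}/N\fa)^{1/d}$ for all $\sigma$. Then $\alpha_\fa$ has polynomial height, and $\alpha_\fa\fa$ is integral of norm at most $D^{1/2}$.

Fix $\p$, $y$ and $\psi$, and divide $\T$ into $\lesssim1$ arcs of length at most $\eta/2$. Sort the ideals $\fa$ according to four data: the ideal $\alpha_\fa\fa$, the dyadic type of $\alpha_\fa$, the class of $\alpha_\fa$ modulo the elements $\equiv1\bmod\p$, and the arc containing $\psi(\alpha_\fa)$. The first datum fixes the valuation of $\alpha_\fa$ at $\p$, so there are $\lesssim D^{1/2}N\p$ classes. If $\fa$ and $\fs$ are in the same class, then $z=\alpha_\fa/\alpha_\fs$ satisfies
\[
z\fa=\fs,\qquad\tfrac12\le|\sigma z|\le2,\qquad z\equiv1\bmod\p,\qquad\|\psi(z)\|\le\eta/2 .
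\]
In particular $z$ is a $P$-unit of height at most $2^dT$. At most $M$ pairs have $zy=1$, and $M\ge HD^d$. By the Cauchy--Schwarz inequality there remain
\begin{equation}\label{eq:pairs}
\gtrsim\delta^2T^2/(D^{1/2}N\p)
\end{equation}
pairs $(\fa,\fs)$ with $zy\neq1$. For each of them, $\fn=(1-zy)\fa\fd$ is a nonzero integral ideal, divisible by $\p$, of norm at most $3^dT\hgt(y)$.

We bound the number of pairs that give the same $\fn$. The pair is determined by $\fn$ and $t=1/(1-zy)$. We have
\[
t\O=\fa\fd\fn^{-1},\qquad(t-1)\O=\fs\,(y\fd)\,\fn^{-1}.
\]
The integral ideals $\fd$ and $y\fd$ are coprime. So the difference of two possible values of $t$ lies in $\fb=\fd\,(y\fd)\,\fn^{-1}$.

Fix the dyadic type of $t$. Then $|\sigma t|\le\rho_\sigma$ for some radii with $\prod\rho_\sigma=2^dTN\fd/N\fn$. Also $|\sigma(t-1)|=|\sigma(zyt)|\le2|\sigma y|\rho_\sigma$. So the differences lie in the box with radii $4\rho_\sigma\min(1,|\sigma y|)$. For this box and the ideal $\fb$, the ratio $Q$ of Lemma \ref{lem:box} is
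\[
\frac{8^dT\prod_\sigma\min(1,|\sigma y|)}{N(y\fd)}=\frac{8^dT}{\hgt(1/y)}=\frac{8^dT}{\hgt(y)}\ge D^d .
\]
Hence each $\fn$ comes from $\lesssim T/(D^{1/2}\hgt(y))$ pairs.

Comparing with \eqref{eq:pairs}, we get $\gtrsim\delta^2T\hgt(y)/N\p$ distinct ideals $\fc=\fn\p^{-1}$. Let $T'$ be the least power of $2$ above $3^dT\hgt(y)/N\p$. Then these $\fc$ have density $\gtrsim\delta^2$ among the integral ideals of norm at most $T'$.

It remains to make a choice that serves for all $\p$, $y$ and $\psi$. Let $\Sigma$ be given by Lemma \ref{lem:gen} for the $P$-units of height at most $2^dT$. Sort the homomorphisms $\psi$ by their values on $\Sigma$, to within $\eta/(2|\Sigma|)$, and fix one representative in each class. A homomorphism and its representative differ by at most $\eta/2$ on every $z$ above. The logarithm of the number of triples $(\p,y,\text{representative})$ is $\lesssim|P|$, and $T'$ takes $\lesssim1$ values. So some set of $\lesssim|P|\delta^{-2}$ ideals of polynomial norm contains a suitable $\fc$ for every triple. Let $S$ consist of $P$ and the prime factors of these ideals. Then $(1-zy)\fd\p^{-1}=\fc\fa^{-1}$ is an $S$-ideal.
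\end{proof}

\section{$K_2$ of rings of integers}

\begin{prop}\label{prop:K2}
If $P$ and $\delta$ satisfy $(*)$, then $\log|K_2(\O)|\lesssim|P|^2\delta^{-4}$.
\end{prop}

\begin{proof}
Let $H_0=D^A$, with $A$ as in Lemma \ref{lem:vanish}. In this proof $\p$ and $\q$ denote primes of norm at most $H_0$.

\emph{Step 1: the sets of primes.} Let $S_0$ be given by Lemma \ref{lem:cover} for $H_0$. For $\p\notin S_0$, put $\pi_\p=x_\p$, and let $g_r$, for $r\in(\O/\p)^\times$, be the representatives provided by that lemma.

Every $x$ of height at most $H_0$ is a product of $O(\log D)$ factors, each of which is some $\pi_\p^{\pm1}$ or an $S_0$-unit of polynomial height. Indeed, let $\fa$ and $\fb$ be the parts prime to $S_0$ of the numerator and denominator of $x$. Then $xx_\fb/x_\fa$ is an $S_0$-unit. We then remove the prime factors of $\fa$ and $\fb$ one at a time, using that $x_{\fa'\p}/(x_{\fa'}\pi_\p)$ is an $S_0$-unit. Let $H_1\ge H_0$ be a polynomial bound for the heights of all these factors and of the $g_r$.

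Apply Lemma \ref{lem:rel} with $H=H_1^2$, and add the resulting primes to $S_0$ to get $S_1$. Given distinct $\p,\q\notin S_1$, choose $g_r$ so that $y=\pi_\q g_r\equiv1\bmod\p$. The lemma, with $\psi=0$, gives a relation
\begin{equation}\label{eq:rel1}
1-\pi_\q v=\pi_\p u,
\end{equation}
where $u$ and $v=g_rz$ are $S_1$-units. Their heights are at most a polynomial bound $H_2\ge H_1$.

Apply Lemma \ref{lem:rel} again with $H=H_2^3$, and add the resulting primes to $S_1$ to get $S_2$. Let $\p\notin S_2$, let $y\equiv1\bmod\p$ be an $S_1$-unit of height at most $H_2^3$, and let $\psi$ be arbitrary. We obtain a relation
\begin{equation}\label{eq:rel2}
1-zy=\pi_\p w,\qquad\|\psi(z)\|\le\eta,
\end{equation}
where $w$ and $zy$ are $S_2$-units. Their heights are at most a polynomial bound $H_3\ge H_2$.

\emph{Step 2: a character that is small on $S_2$-units.} Let $\Sigma$ be given by Lemma \ref{lem:gen} for $S_2$ and $H_3$. Then $|\Sigma|\lesssim|P|\delta^{-2}$. It suffices to show that
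\[
|K_2(\O)|\le\lceil|\Sigma|^2/\eta\rceil^{|\Sigma|^2}.
\]
Suppose not, and extend each character of $K_2(\O)$ to $K_2(F)$. By the pigeonhole principle, two of the extensions agree to within $\eta/|\Sigma|^2$ on $\Sigma\times\Sigma$. Their difference $\omega$ is nontrivial on $K_2(\O)$, and
\begin{equation}\label{eq:small1}
\|\omega(u,u')\|\le\eta\quad\text{for all $S_2$-units $u,u'$ of height at most }H_3 .
\end{equation}

\emph{Step 3: correction by tame symbols.} Let $\p\notin S_2$ and $\psi=\omega(\pi_\p,\cdot)$. For $y$ as in \eqref{eq:rel2}, the Steinberg relation gives
\[
0=\omega(\pi_\p w,zy)=\psi(z)+\psi(y)+\omega(w,zy).
\]
Hence $\|\psi(y)\|\le2\eta$.

In particular $\psi(g_r)+\psi(g_{r'})-\psi(g_{rr'})$ has a real lift $e(r,r')$ of absolute value at most $2\eta$. As $\eta$ is small, $e$ is a real $2$-cocycle on the finite group $(\O/\p)^\times$. Let $\beta(r)$ be the average of $e(r,r')$ over $r'$. Averaging the cocycle identity gives $e(r,r')=\beta(r)+\beta(r')-\beta(rr')$. Thus $\chi_\p(r)=\psi(g_r)-\beta(r)$ is a character of $(\O/\p)^\times$.

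Let $u$ be an $S_1$-unit of height at most $H_2$ in the class $r$. Taking $y=u/g_r$, we get $\|\psi(u)-\chi_\p(r)\|\le4\eta$. Now replace $\omega$ by
\[
\omega-\sum_{\p\notin S_2}\chi_\p\circ\partial_\p .
\]
This changes neither its restriction to $K_2(\O)$ nor its values on pairs of $S_2$-units. We now have
\begin{equation}\label{eq:small2}
\|\omega(\pi_\p,u)\|\le4\eta\quad\text{for all $\p\notin S_1$ and all $S_1$-units $u$ of height at most }H_2 .
\end{equation}
For $\p\in S_2\smallsetminus S_1$ this is contained in \eqref{eq:small1}.

\emph{Step 4: conclusion.} For distinct $\p,\q\notin S_1$, the relation \eqref{eq:rel1} gives $\omega(\pi_\p u,\pi_\q v)=0$. Expanding and using \eqref{eq:small1} and \eqref{eq:small2}, we get $\|\omega(\pi_\p,\pi_\q)\|\le9\eta$. The same bound holds for $\omega(\pi_\p,\pi_\p)=\omega(\pi_\p,-1)$.

For $\p\in S_1\smallsetminus S_0$, the element $\pi_\p$ is itself an $S_1$-unit of height at most $H_1$. The factorization of Step 1 therefore gives
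\[
\|\omega(x,y)\|\ll\eta(\log D)^2=(\log D)^{-1}
\]
for all $x,y$ of height at most $H_0$. By Lemma \ref{lem:vanish}, $\omega$ vanishes on $K_2(\O)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:K2}]
Let $P$ be the set of primes of norm at most $R$, for some $R\le D$ to be chosen. Then $|P|\le dR$. We check ($*$) with $T=R^k$, where $k\ll\log D/\log R$.

For (1), take $R=D^{1/2+\varepsilon}$ with $\varepsilon$ small. Count the ideals of norm at most $R$ with a smooth weight. By the convexity bound for $\zeta_F$, the count is a constant multiple of $R\operatorname{Res}_{s=1}\zeta_F$, with an error $O_{d,\varepsilon}(R^{1/2}D^{1/4+\varepsilon/4})$. By the Brauer--Siegel theorem the residue is $\gg_{d,\varepsilon}D^{-\varepsilon/8}$. So there are $\gg_{d,\varepsilon}RD^{-\varepsilon}$ such ideals. Here $k$ is bounded. Taking products of $k$ of these ideals and using the divisor bound, we obtain ($*$) with $\delta=D^{-O(\varepsilon)}$, once $D$ is large in terms of $d$ and $\varepsilon$. Proposition \ref{prop:K2} then gives the bound $D^{1+O(\varepsilon)}$.

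For (2), take $\log R=\sqrt{\log D\log\log D}$. The function $\zeta_F$ has $O(\log D+\log(|t|+2))$ nontrivial zeros with imaginary part in $[t,t+1]$. Under the hypothesis, the explicit formula therefore counts the prime powers of norm at most $R$, with logarithmic and smooth weights, with an error $O(R^{31/32}\log D)$. This error is $o(R)$, so $|P|\gg R/\log R$. There are at least $|P|^k/k!$ products of $k$ primes of $P$. Hence ($*$) holds with
\[
\delta=(\log D)^{-O(\log D/\log R)}=R^{-O(1)},
\]
and Proposition \ref{prop:K2} gives $\log|K_2(\O)|\le R^{O(1)}$.
\end{proof}

\begin{rmk}
For a finite set $S$ of primes, the localization sequence gives $|K_2(\O_F[S^{-1}])|=|K_2(\O_F)|\prod_{\p\in S}(N\p-1)$. So Theorem \ref{thm:K2} also improves the bounds of \cite[\S6]{Emery} for rings of $S$-integers.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{ABFG} M. Ab\'ert, N. Bergeron, M. Fr\k{a}czyk and D. Gaboriau, \emph{On homology torsion growth}, J. Eur. Math. Soc. 27 (2025).

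\bibitem{Ash} A. Ash, \emph{Deformation retracts with lowest possible dimension of arithmetic quotients of self-adjoint homogeneous cones}, Math. Ann. 268 (1984).

\bibitem{BGS} U. Bader, T. Gelander and R. Sauer, \emph{Homology and homotopy complexity in negative curvature}, J. Eur. Math. Soc. 22 (2020).

\bibitem{BallGS} W. Ballmann, M. Gromov and V. Schroeder, \emph{Manifolds of nonpositive curvature}, Birkh\"auser, 1985.

\bibitem{BMS} H. Bass, J. Milnor and J.-P. Serre, \emph{Solution of the congruence subgroup problem for $\SL_n$ $(n\ge3)$ and $\mathrm{Sp}_{2n}$ $(n\ge2)$}, Publ. Math. IH\'ES 33 (1967).

\bibitem{BT} H. Bass and J. Tate, \emph{The Milnor ring of a global field}, in Algebraic $K$-theory II, Lecture Notes in Math. 342, Springer, 1973.

\bibitem{BEH} E. Bayer-Fluckiger, V. Emery and J. Houriet, \emph{Hermitian lattices and bounds in $K$-theory of algebraic integers}, arXiv:1406.5953.

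\bibitem{BG} K. Belabas and H. Gangl, \emph{Generators and relations for $K_2\O_F$}, $K$-Theory 31 (2004).

\bibitem{Brown} K. Brown, \emph{Cohomology of groups}, Springer, 1982.

\bibitem{CT} Cureton and Thorner, preprint, 2026, Theorem 1.1 and Corollary 1.2, as quoted in \cite{Liu}.

\bibitem{dlT} A. de la Torre Dur\'an, \emph{Perfect forms and torsion bounds in algebraic $K$-theory over totally real and CM fields}, arXiv:2611.06300.

\bibitem{Dob} E. Dobrowolski, \emph{On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. 34 (1979).

\bibitem{Emery} V. Emery, \emph{Torsion homology of arithmetic lattices and $K_2$ of imaginary fields}, arXiv:1303.6132.

\bibitem{EM} A. Eskin and G. Margulis, \emph{Recurrence properties of random walks on finite volume homogeneous manifolds}, in Random walks and geometry, de Gruyter, 2004.

\bibitem{FHR} M. Fr\k{a}czyk, S. Hurtado and J. Raimbault, \emph{Topological complexity of arithmetic locally symmetric spaces}, arXiv:2202.13619.

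\bibitem{FHR2} M. Fr\k{a}czyk, S. Hurtado and J. Raimbault, \emph{Benjamini--Schramm convergence of arithmetic locally symmetric spaces}, arXiv:2602.01784.

\bibitem{Garland} H. Garland, \emph{A finiteness theorem for $K_2$ of a number field}, Ann. of Math. 94 (1971).

\bibitem{Gel04} T. Gelander, \emph{Homotopy type and volume of locally symmetric manifolds}, Duke Math. J. 124 (2004).

\bibitem{Gel11} T. Gelander, \emph{Volume versus rank of lattices}, J. Reine Angew. Math. 661 (2011).

\bibitem{Gro} R. Groenewegen, \emph{Bounds for computing the tame kernel}, Math. Comp. 73 (2004).

\bibitem{HM} J. Hafner and K. McCurley, \emph{A rigorous subexponential algorithm for computation of class groups}, J. Amer. Math. Soc. 2 (1989).

\bibitem{vdK} W. van der Kallen, \emph{Injective stability for $K_2$}, Ann. Sci. \'Ecole Norm. Sup. 9 (1976).

\bibitem{KS} G. Kapon and R. Slutsky, \emph{Betti numbers of negatively curved orbifolds with coefficients in arbitrary fields}, arXiv:2602.08595.

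\bibitem{Liu} B. Liu, \emph{Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis}, arXiv:2610.26835.

\bibitem{Milnor} J. Milnor, \emph{Introduction to algebraic $K$-theory}, Princeton Univ. Press, 1971.

\bibitem{OAI} OpenAI, \emph{The Quasi-Riemann Hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint, 2026, github.com/openai/math.

\bibitem{Rag} M. S. Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.

\bibitem{Samet} I. Samet, \emph{Betti numbers of finite volume orbifolds}, Geom. Topol. 17 (2013).

\bibitem{Senska} H. Senska, \emph{Homology bounds for hyperbolic orbifolds}, arXiv:2012.15322.

\bibitem{Slutsky} R. Slutsky, \emph{Sparse random covers and growth of torsion in first homology}, arXiv:2608.05037.

\bibitem{Soule99} C. Soul\'e, \emph{Perfect forms and the Vandiver conjecture}, J. Reine Angew. Math. 517 (1999).

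\bibitem{Soule03} C. Soul\'e, \emph{A bound for the torsion in the $K$-theory of algebraic integers}, Doc. Math., Extra Vol. Kato (2003).

\end{thebibliography}

\end{document}
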